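# The endpoint affine Stein–Tomas inequality for all convex surfaces and all algebraic surfaces in ℝ³

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the L^{4/3} → L² Fourier restriction inequality, with affine surface measure, for every convex surface in ℝ³, with an absolute constant. We also prove it for every real algebraic surface, with a constant that depends only on the degree d. The constant is O(d^{3/4}) in general and O(d^{1/2}) for polynomial graphs, and both rates are optimal. The proof adapts the reciprocal splitting that Li, Shen and Wang introduced for the Radon transform.

## 1. Introduction

Let S ⊂ ℝ³ be a surface with Gaussian curvature K. Its affine surface measure is dμ = |K|^{1/4} dS. On the graph of a function φ(u) this equals |det D²φ(u)|^{1/4} du. Let 𝓡(S) ∈ [0,∞] be the best constant in

$$
\|\hat f\|_{L^2(S,\mu)}\le \mathcal R(S)\,\|f\|_{L^{4/3}(\mathbb R^3)},\qquad f\in\mathcal S(\mathbb R^3). \tag{1}
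$$

The Stein–Tomas theorem says that 𝓡(S) < ∞ if S is smooth and compact and K never vanishes. The constant 𝓡(S) is affine invariant. The L² affine restriction problem asks for bounds that allow K to vanish and are uniform over natural classes of surfaces. The model is Sjölin's theorem [Sj], which is uniform over all convex plane curves.

### Previous results

Some hypothesis on S is needed. Inequality (1) fails for certain oscillating C^∞ graphs [Li, Section 1]. Carbery and Ziesler [CZ] showed that K ≥ 0 does not suffice for a universal bound. They also observed that (1) implies an affine isoperimetric inequality, which points to convexity as a natural hypothesis.

The best positive results that we know of are the following.

* **Weak type.** Oberlin [O1, O2] proved (1) with L^{2,∞} in place of L², under multiplicity hypotheses. His bound is uniform over polynomial graphs of a given degree.
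* **An ε loss.** J. Li [Li] proved (1) for compact smooth surfaces with |K|^{1/4+ε} in place of |K|^{1/4}. He also proved it with |K|^{1/4} and a loss of R^ε, for f supported in a ball of radius R. His bounds are uniform for polynomial graphs over the unit square with bounded degree and bounded coefficients.
* **Special surfaces.** Inequality (1) itself is known for classes of surfaces of revolution [AS, CKZ1, Sh]. It is also known for graphs of polynomials of the form p₁(u₁)+p₂(u₂) [KPV], of homogeneous polynomials [CKZ2], and of mixed homogeneous polynomials [Pa].

In [CKZ2] the constant depends on the polynomial, and Carbery, Kenig and Ziesler ask for one that depends only on the degree. Li records as open whether the ε loss is necessary for polynomial surfaces or for convex surfaces of finite type.

### New results

Throughout, C and the constants implicit in ≲, ≳ and ≈ are absolute.

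**Theorem A.** *Let S be the graph of a convex function on an open convex subset of ℝ², or the boundary of a convex subset of ℝ³ with nonempty interior. Then 𝓡(S) ≤ C.*

No smoothness, symmetry, compactness or finite type assumption is made. The curvature is understood almost everywhere, in the sense of Alexandrov.

For the second theorem, let F be smooth on an open subset of ℝ³, and let S be a relatively open subset of {F = 0, ∇F ≠ 0}. Consider the system

$$
F(\xi)=0,\qquad F(c\pm\xi)=0,\qquad v\cdot\nabla F(\xi)=0. \tag{2}
$$

Let m(S) be the supremum, over c, v ∈ ℝ³ and the sign, of the number of nondegenerate solutions with ξ ∈ S and c ± ξ ∈ S. Nondegenerate means that the Jacobian determinant of the system in ξ is nonzero.

**Theorem B.** *For every such surface, 𝓡(S) ≤ C m(S)^{1/4}.*

Here K may vanish and change sign.

**Corollary C.**

1. *If S is the graph over ℝ² of a real polynomial of degree at most d, then 𝓡(S) ≤ C d^{1/2}.*
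2. *If S = {F = 0, ∇F ≠ 0} for a real polynomial F of degree at most d, then 𝓡(S) ≤ C d^{3/4}.*
3. *Both rates of growth in d are optimal.*
4. *If S is a compact piece of a real-analytic surface, then 𝓡(S) < ∞.*

These results answer the questions of [CKZ2] and [Li] quoted above.

Interpolation with the L¹ → L^∞ bound gives L^p → L^{p'/2}(μ) restriction for 1 ≤ p ≤ 4/3, uniformly over the same classes. Duality gives the Strichartz estimate

$$
\big\|\,|\det D^2\varphi|^{1/8}(-i\nabla)\;e^{it\varphi(-i\nabla)}w\big\|_{L^4(\mathbb R^{1+2})}\le C_\varphi\|w\|_{L^2(\mathbb R^2)} .
$$

Here C_φ ≤ C for every convex φ, and C_φ ≤ C d^{1/2} for every polynomial φ of degree d.

### The method

To bound the adjoint Radon transform in L⁶, L. Li, R. Shen and C. Wang [LSW] expand the sixth power and apply a weighted Cauchy–Schwarz inequality to two triples of variables. With a fixed splitting, the resulting integral diverges. Their key idea is to choose the splitting separately for each configuration, so as to maximize a product of two determinants. They call the two halves *reciprocal*.

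We expand an L⁴ norm, so there are four points and three ways to pair them. To each pair we attach a weight whose integral is bounded for a geometric reason. At each configuration we choose the pairing that maximizes the product of its two weights. The main task is to show that this maximum always dominates the product of the four affine densities.

Section 2 sets up this scheme. Section 3 proves Theorem B, Section 4 proves Theorem A, and Section 5 proves Corollary C. Sections 3 and 4 are independent of each other.

## 2. Reciprocal pairings

Let S and F be as in Theorem B. We discard the set {K = 0}, which has μ-measure zero.

Put S₁ = S₂ = S and S₃ = S₄ = −S, with defining functions F₁ = F₂ = F and F₃(ξ) = F₄(ξ) = F(−ξ). The letters **i, j, k, l always denote 1, 2, 3, 4 in some order**. The three pairings are written ij|kl.

At a point ξ_i ∈ S_i define

$$
n_i=\nabla F_i,\qquad d\sigma_i=\frac{dS}{|n_i|},\qquad \kappa_i=K|n_i|^4,\qquad s_i=\operatorname{sgn}\kappa_i,
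$$

$$
B_i(a,b)=D^2F_i\,(n_i\times a,\;n_i\times b)\qquad(a,b\in\mathbb R^3).
$$

The affine measure of S_i is |κ_i|^{1/4}dσ_i, and B_i(n_i,·) = 0. The restriction of D²F_i to the tangent plane has determinant K|n_i|². Also (n×a)×(n×b) = det(n,a,b) n. Hence

$$
B_i(a,a)B_i(b,b)-B_i(a,b)^2=\kappa_i\det(n_i,a,b)^2. \tag{3}
$$

Call a point of S₁×S₂×S₃×S₄ *generic* if all the numbers det(n_i,n_j,n_k), B_i(n_j,n_j) and B_i(n_j,n_k) are nonzero. The generic set 𝒢 is open.

It also has full measure. For fixed ξ_i, each excluded condition is a nontrivial polynomial equation, homogeneous in each of the other normals. The Gauss maps are local diffeomorphisms, so they pull null sets back to null sets.

### 2.1. The Cauchy–Schwarz step

For c ∈ ℝ³ consider the smooth, possibly disconnected, curve

$$
\Gamma_{kl}(c)=\{(\xi_k,\xi_l)\in S_k\times S_l:\ \xi_k+\xi_l=c,\ \ n_k\times n_l\ne0\}.
$$

We parametrize it locally by

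$$
\dot\xi_k=n_k\times n_l=-\dot\xi_l , \tag{4}
$$

so that dt = |dξ_k|/|n_k×n_l|. If G ≥ 0 vanishes where n_k×n_l = 0, the coarea formula gives

$$
\iint G\,d\sigma_k\,d\sigma_l=\int_{\mathbb R^3}\int_{\Gamma_{kl}(c)}G\,dt\,dc. \tag{5}
$$

**Proposition 1.** *Let W_{kl} = W_{lk} be six nonnegative Borel functions on 𝒢, extended by zero. Suppose that there are constants A ≥ 0 and a > 0 such that*

$$
\int_{\Gamma_{kl}(c)}W_{kl}\,dt\le A\quad\text{for all fixed }\xi_i,\ \xi_j,\ c, \tag{6}
$$

$$
\max_{ij|kl}\,W_{ij}W_{kl}\ \ge\ a\,|\kappa_1\kappa_2\kappa_3\kappa_4|^{1/4}\quad\text{on }\mathcal G. \tag{7}
$$

*Then 𝓡(S)⁴ ≤ 3A a^{-1/2}.*

*Proof.* For g ∈ C_c(S) let Eg(x) = ∫ e^{2πi x·ξ} g dμ. By duality it suffices to show that ‖Eg‖₄⁴ ≤ 3Aa^{-1/2}‖g‖⁴_{L²(μ)}.

Put g_i(ξ) = |g(±ξ)| |κ_i|^{1/8} on S_i = ±S. Then ‖g_i‖_{L²(σ_i)} = ‖g‖_{L²(μ)}. Let h be the Fourier transform of e^{-ε|x|²}, so that h ≥ 0 and ∫h = 1. Expanding the fourth power gives

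$$
\int|Eg|^4e^{-\varepsilon|x|^2}dx\le\int_{\mathcal G}\prod_{i=1}^4 g_i|\kappa_i|^{1/8}\,d\nu,
\qquad d\nu=h(\xi_1+\dots+\xi_4)\prod_{i=1}^4 d\sigma_i .
$$

Split 𝒢 according to which pairing attains the maximum in (7). By Cauchy–Schwarz, the part belonging to ij|kl contributes at most

$$
a^{-1/2}\Big(\int g_i^2g_j^2\,W_{kl}\,d\nu\Big)^{1/2}\Big(\int g_k^2g_l^2\,W_{ij}\,d\nu\Big)^{1/2}.
$$

By (5) and (6), for fixed ξ_i and ξ_j,

$$
\iint h(\xi_1+\dots+\xi_4)\,W_{kl}\,d\sigma_k\,d\sigma_l\le A\int h(\xi_i+\xi_j+c)\,dc=A .
$$

So each of the three parts is at most Aa^{-1/2}‖g‖⁴_{L²(μ)}. Now let ε → 0. ∎

### 2.2. Invariants of four points

On 𝒢, Cramer's rule gives smooth nonvanishing functions λ₁,…,λ₄ with

$$
\sum_i\lambda_in_i=0,\qquad |\lambda_l|=|\det(n_i,n_j,n_k)|.
$$

Put δ_i = |κ_i|^{1/2}|λ_jλ_kλ_l|, and define

$$
x_{il}=-\frac{\lambda_j\lambda_kB_i(n_j,n_k)}{\delta_i},\qquad
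y_{ij}=\frac{\lambda_j^2B_i(n_j,n_j)}{\delta_i},\qquad
\omega_i=\lambda_i^2|\kappa_i|^{1/2}.
$$

All these numbers are nonzero, and the order of the subscripts matters.

The three vectors λ_jn_j, λ_kn_k, λ_ln_l form a triangle in ℝ³/ℝn_i. If B_i is positive definite on this quotient, the x's are the cotangents of the angles of the triangle, and the y's are its normalized squared side lengths.

In every signature, the relation B_i(n_j, λ_jn_j+λ_kn_k+λ_ln_l) = 0 and identity (3) give

$$
y_{ij}=x_{ik}+x_{il},\qquad y_{ij}\,y_{ik}=x_{il}^2+s_i . \tag{8}
$$

Consequently

$$
x_{ij}x_{ik}+x_{ik}x_{il}+x_{il}x_{ij}=s_i. \tag{9}
$$

We also record that

$$
|B_i(n_j,n_j)|=|y_{ij}|\,|\kappa_i|^{1/2}\Big|\frac{\lambda_k\lambda_l}{\lambda_j}\Big|,\qquad
|B_i(n_j,n_k)|=|x_{il}|\,|\kappa_i|^{1/2}|\lambda_l|. \tag{10}
$$

Our weights will have the form W_{kl} = V_{kl}/|λ_kλ_l|. Condition (7), with an absolute constant a, then becomes

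$$
\max_{ij|kl}V_{ij}V_{kl}\gtrsim(\omega_1\omega_2\omega_3\omega_4)^{1/2}. \tag{11}
$$

Both constructions use the function

$$
X_{ij}(p)=\frac{B_i(n_j,p)}{|\kappa_i|^{1/2}\det(n_i,n_j,p)},\qquad p\in\mathbb R^3\setminus\operatorname{span}(n_i,n_j).
$$

It is a ratio of two linear forms in p whose coefficients depend only on ξ_i and ξ_j.

## 3. Proof of Theorem B

### 3.1. The weights

Let γ = 1/560. For s = ±1 and x with x ≠ 0 and x²+s ≠ 0, put

$$
N_s(x)=\max\big(|x^2+s|,\ |x^2+s|^{-1}\big),
$$

$$
\psi_s(x)=\begin{cases}|x|^{\gamma-1},&|x|<\tfrac12,\\[2pt] |x|^{-1}|x^2+s|^{-1/2}N_s(x)^{1/4},&|x|\ge\tfrac12.\end{cases}
$$

The function ψ_s is even. It is integrable, since it decays like |x|^{-3/2} and its singularities have order 1−γ at 0 and at most 3/4 at ±1.

Write ψ_{il} = ψ_{s_i}(x_{il}), and define

$$
E_{kl}=\psi_{il}\,|y_{ij}x_{kj}|+\psi_{jl}\,|y_{ji}x_{ki}|,\qquad
V_{kl}=E_{kl}\,\omega_k+E_{lk}\,\omega_l .
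$$

**Lemma 2.** *The weights W_{kl} = V_{kl}/|λ_kλ_l| satisfy (6) with A = C m(S).*

*Proof.* Fix ξ_i, ξ_j and c. On the generic part of Γ_{kl}(c) consider the function X = X_{ij}(n_k). By (10), |X| = |x_{il}|.

The expression [a,b] = det(n_i,a,b) is an area form on ℝ³/ℝn_i. Therefore

$$
[n_j,p]\,\dot p-[n_j,\dot p]\,p=-[p,\dot p]\,n_j \pmod{n_i}.
$$

Apply B_i(n_j,·) to this identity with p = n_k. The quotient rule then gives

$$
|\dot X|=\frac{|B_i(n_j,n_j)|\,|\det(n_i,n_k,\dot n_k)|}{|\kappa_i|^{1/2}\lambda_l^2}.
$$

By (4), ṅ_k = D²F_k (n_k×n_l), so |det(n_i,n_k,ṅ_k)| = |B_k(n_i,n_l)|. Using (10) twice, we obtain

$$
|\dot X|=\frac{|y_{ij}x_{kj}|\,\omega_k}{|\lambda_k\lambda_l|}\ne0. \tag{12}
$$

For z ∈ ℝ, the equation X = z can be written as v·n_k = 0, where v depends only on ξ_i, ξ_j and z. By (12), the derivative of v·n_k along the curve is nonzero at each solution. Each solution is therefore a nondegenerate solution of

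$$
F_k(\xi)=0,\qquad F_l(c-\xi)=0,\qquad v\cdot\nabla F_k(\xi)=0 .
$$

Up to sign changes of ξ, c and v, this is system (2). So X takes each value at most m(S) times. The area formula gives

$$
\int_{\Gamma_{kl}(c)}\frac{\psi_{il}\,|y_{ij}x_{kj}|\,\omega_k}{|\lambda_k\lambda_l|}\,dt
=\int\psi_{s_i}(X)\,|\dot X|\,dt\le m(S)\,\|\psi_{s_i}\|_{L^1}.
$$

The other three terms of W_{kl} are obtained by exchanging i with j, k with l, or both. ∎

### 3.2. One pairing is always good

Put P_{ij|kl} = E_{ij}E_{ji}E_{kl}E_{lk}. By the arithmetic–geometric mean inequality,

$$
V_{ij}V_{kl}\ge4\,P_{ij|kl}^{1/2}\,(\omega_1\omega_2\omega_3\omega_4)^{1/2}.
$$

So (11) follows from the next lemma.

**Lemma 3.** *At every generic point, max P_{ij|kl} ≳ 1.*

*Proof.* By (9), some of the twelve numbers x_{il} have modulus at least 1/2. Among these, choose one that maximizes N_{s_i}(x_{il}). Relabel so that it is x₁₄, and let N ≥ 1 be the maximum.

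Since N_s(x) ≤ 4/3 for |x| < 1/2, all twelve numbers satisfy N^{-1} ≲ |x_{il}²+s_i| ≲ N. With (8), this gives, for all indices,

$$
|x_{il}|\lesssim N^{1/2},\qquad N^{-3/2}\lesssim|y_{ij}|\lesssim N^{1/2},\qquad \psi_{il}\gtrsim N^{-1}.
$$

Hence

$$
E_{kl}\gtrsim N^{-5/2}\big(|x_{kj}|+|x_{ki}|\big)\ge N^{-5/2}|y_{kl}|\gtrsim N^{-4}.
$$

If some E_{kl} is at least N^{12}, then P_{ij|kl} ≳ 1 and we are done. We may therefore assume that every E_{kl} is at most N^{12}. Then

$$
\psi_{il}\,|x_{kj}|\lesssim N^{14}\quad\text{for every ordering }i,j,k,l. \tag{13}
$$

Note that ψ_s(x) ≥ |x|^{-1/2} for |x| < 1/2. Since |x₁₄| ≥ 1/2, (13) gives ψ₂₃, ψ₃₂ ≲ N^{14}. Thus

$$
|x_{23}|,\ |x_{32}|\gtrsim N^{-28}.
$$

Next, (13) applied to ψ₄₁|x₂₃| gives ψ₄₁ ≲ N^{42}. Thus

$$
|x_{41}|\gtrsim N^{-84}.
$$

Let k ↦ k′ be the involution 1↔4, 2↔3. The product P_{12|34}P_{13|24} is the product of the eight E_{kl} with l ≠ k′. For each of them, keep one term:

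$$
E_{kl}\ge\psi_{l'l}\,|y_{l'k'}|\,|x_{kk'}| .
$$

Multiply these eight inequalities and use the second identity in (8). This gives

$$
P_{12|34}\,P_{13|24}\ge\prod_{i=1}^4H_{s_i}(x_{ii'}),\qquad H_s(x):=\psi_s(x)^2\,x^2\,|x^2+s| .
$$

For |x| ≥ 1/2 we have H_s(x) = N_s(x)^{1/2} ≥ 1. For |x| < 1/2 we have H_s(x) ≥ ¾|x|^{2γ}. Therefore

$$
P_{12|34}\,P_{13|24}\gtrsim N^{1/2}\,N^{-2\gamma(28+28+84)}=1 . \qquad∎
$$

Lemmas 2 and 3 and Proposition 1 prove Theorem B.

## 4. Proof of Theorem A

For convex surfaces we have no bound on m(S), so we need different weights. They come from a classical fact: a linear functional attains its maximum on a strictly convex set at no more than one point.

Until §4.3, let S be the graph of a smooth function φ with D²φ > 0 on an open convex set. Take F(u,z) = φ(u) − z. Then each F_i is convex and each B_i is positive semidefinite. We have s_i = 1 and y_{ij} > 0, and

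$$
n_i(\xi)\cdot(\xi'-\xi)<0\qquad\text{for distinct }\xi,\xi'\in S_i. \tag{14}
$$

### 4.1. The weights

For a given pair k, l and 0 < τ < 1, put

$$
D_i(\tau)=(1-\tau)\sqrt{y_{ik}}+\tau\sqrt{y_{il}},\qquad D_j(\tau)=(1-\tau)\sqrt{y_{jk}}+\tau\sqrt{y_{jl}} .
$$

In this section we define

$$
V_{kl}=(y_{ij}y_{ji})^{7/16}\int_0^1\frac{(1-\tau)\,y_{kl}\,\omega_k+\tau\,y_{lk}\,\omega_l}{\big(D_i(\tau)D_j(\tau)\big)^{9/8}}\,d\tau . \tag{15}
$$

This is symmetric in k and l.

**Lemma 4.** *The weights W_{kl} = V_{kl}/|λ_kλ_l| satisfy (6) with an absolute constant A.*

*Proof.* Fix ξ_i, ξ_j and c, and let Γ be the generic part of Γ_{kl}(c). We may assume that Γ is nonempty. On Γ×(0,1) define

$$
p=(1-\tau)|\lambda_k|\,n_k-\tau|\lambda_l|\,n_l,\qquad \theta=\frac{|\det(n_i,n_j,p)|}{|\lambda_k\lambda_l|}.
$$

Then θ equals either 1 or |1−2τ|. We discard τ = 1/2, so that 0 < θ ≤ 1. Consider the map

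$$
\Phi=\big(X_{ij}(p),\,X_{ji}(p)\big)\in\mathbb R^2 .
$$

*Step 1: Φ is at most two-to-one.* We have Φ = (L₁p/L₃p, L₂p/L₃p), where L is the fixed linear map

$$
Lp=\big(\kappa_i^{-1/2}B_i(n_j,p),\ -\kappa_j^{-1/2}B_j(n_i,p),\ \det(n_i,n_j,p)\big).
$$

The vectors Ln_j, Ln_i, Ln_k form a triangular matrix. With (10), this gives

$$
|\det L|=\frac{B_i(n_j,n_j)\,B_j(n_i,n_i)}{(\kappa_i\kappa_j)^{1/2}}
=y_{ij}y_{ji}\,\frac{\lambda_k^2\lambda_l^2}{|\lambda_i\lambda_j|}\ne0 .
$$

So the value of Φ determines the line ℝp.

Let (ξ′_k,ξ′_l) be any other point of Γ. Since ξ′_l − ξ_l = −(ξ′_k − ξ_k), inequality (14) gives

$$
p\cdot(\xi_k'-\xi_k)=(1-\tau)|\lambda_k|\,n_k\cdot(\xi_k'-\xi_k)+\tau|\lambda_l|\,n_l\cdot(\xi_l'-\xi_l)<0 .
$$

Thus the ray ℝ₊p determines the point of Γ, as the unique maximizer of a linear functional. It then determines τ, because n_k and n_l are independent. A line contains two rays, which proves the claim.

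*Step 2: the Jacobian.* We have p×∂_τp = −|λ_kλ_l| n_k×n_l. The terms of ∂_tp in which a λ is differentiated are orthogonal to this vector. So (4) and (10) give

$$
\begin{aligned}
|\det(p,\partial_\tau p,\partial_tp)|
&=|\lambda_k\lambda_l|\big((1-\tau)|\lambda_k|B_k(n_l,n_l)+\tau|\lambda_l|B_l(n_k,n_k)\big)\\
&=|\lambda_i\lambda_j|\big((1-\tau)y_{kl}\omega_k+\tau y_{lk}\omega_l\big).
\end{aligned}
$$

The Jacobian of Φ with respect to (t,τ) is therefore

$$
J=\frac{|\det L|\,|\det(p,\partial_\tau p,\partial_tp)|}{|L_3p|^3}
=\frac{y_{ij}y_{ji}\big((1-\tau)y_{kl}\omega_k+\tau y_{lk}\omega_l\big)}{\theta^3\,|\lambda_k\lambda_l|}.
$$

*Step 3: integration.* The triangle inequality for the seminorm defined by B_i gives B_i(p,p) ≤ δ_iD_i(τ)². By (3),

$$
1+X_{ij}(p)^2=\frac{B_i(n_j,n_j)\,B_i(p,p)}{\kappa_i\det(n_i,n_j,p)^2}\le\frac{y_{ij}\,D_i(\tau)^2}{\theta^2}.
$$

The same holds with i and j exchanged.

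The function Ψ(z₁,z₂) = ((1+z₁²)(1+z₂²))^{-9/16} is integrable on ℝ². The last two displays give

$$
\Psi(\Phi)\,J\ \ge\ \theta^{-3/4}\,\frac{(y_{ij}y_{ji})^{7/16}}{|\lambda_k\lambda_l|}\cdot\frac{(1-\tau)y_{kl}\omega_k+\tau y_{lk}\omega_l}{(D_iD_j)^{9/8}} .
$$

Since θ ≤ 1, Step 1 and the area formula give

$$
\int_\Gamma W_{kl}\,dt\le\int_\Gamma\int_0^1\Psi(\Phi)\,J\,d\tau\,dt\le2\|\Psi\|_{L^1(\mathbb R^2)} . \qquad∎
$$

### 4.2. One pairing is always good

**Lemma 5.** *The quantities (15) satisfy (11).*

*Proof.* We first normalize. Put

$$
Y_i=\max_{j\ne i}y_{ij},\qquad t_{ij}=(y_{ij}/Y_i)^{1/2}\le1,\qquad r_i=\min_{j\ne i}t_{ij},\qquad M_i=Y_i\,\omega_i ,
$$

and let r = r₁r₂r₃r₄. Inequality (11) is unchanged if all the ω_i are multiplied by the same number. So we may assume that M₁M₂M₃M₄ = 1.

For each i, choose one j with t_{ij} = r_i, and draw an arrow i → j. The numbers t_{ij}, t_{ik}, t_{il} are the side lengths of a triangle whose longest side is 1. Hence

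$$
t_{ij}=r_i\ \text{ if } i\to j,\qquad \tfrac12\le t_{ij}\le1\ \text{ otherwise.}
$$

By (8), y_{ij}y_{ik} ≥ 1. Applied to the shortest and longest sides, this gives Y_i ≥ 1/r_i. Substituting in (15), we get

$$
\frac{V_{ij}V_{kl}}{(\omega_1\omega_2\omega_3\omega_4)^{1/2}}\ \ge\ Q_{ij|kl}:=r^{-3/8}\,(t_{ij}t_{ji}t_{kl}t_{lk})^{7/8}\,I_{ij}\,I_{kl},
$$

where

$$
I_{kl}=\int_0^1\frac{(1-\tau)\,t_{kl}^2M_k+\tau\,t_{lk}^2M_l}{\big[((1-\tau)t_{ik}+\tau t_{il})\,((1-\tau)t_{jk}+\tau t_{jl})\big]^{9/8}}\,d\tau .
$$

We need two lower bounds for I_{kl}. The denominator is at most 1, so always

$$
I_{kl}\gtrsim t_{kl}^2M_k+t_{lk}^2M_l\ \ge\ t_{kl}t_{lk}\,(M_kM_l)^{1/2}. \tag{16}
$$

Suppose now that i → k and j → k, and that max(r_i,r_j) ≤ ρ ≤ 1. For ρ/4 ≤ τ ≤ ρ/2, both factors inside the square bracket are at most 2ρ. Integrating over this interval gives

$$
I_{kl}\gtrsim\rho^{-5/4}\,t_{kl}^2M_k+\rho^{-1/4}\,t_{lk}^2M_l . \tag{17}
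$$

It suffices to show that some product of positive powers of the Q's is ≳ 1. We say that an arrow *lies in* the pairing ij|kl if it joins i and j, or k and l.

**Case 1: some pairing contains no arrow.** For that pairing, (16) gives Q ≳ r^{-3/8} ≥ 1.

From now on suppose that every pairing contains an arrow. Exactly one arrow leaves each vertex, so there is a directed cycle. There are three possibilities.

* A 4-cycle meets only two pairings, so it is excluded.
* If there is a 3-cycle, we can relabel to reach Case 2 below.
* If there is a 2-cycle, the arrows occupy exactly three edges, one from each pairing. Three such edges form a triangle or a star. They cover all four vertices, so they form a star. We can then relabel to reach Case 3.

**Case 2: 1 → 2 → 3 → 1 and 4 → 1.** Put α = r₁r₃ and β = r₂r₄, so that r = αβ. By (16),

$$
I_{12}\gtrsim M_2,\qquad I_{34}\gtrsim M_3,\qquad I_{13}\gtrsim M_1,\qquad I_{24}\gtrsim M_4,\qquad I_{14}I_{23}\gtrsim\beta .
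$$

Therefore

$$
Q_{12|34}\,Q_{13|24}\gtrsim r^{-3/4}\alpha^{7/8}=\alpha^{1/8}\beta^{-3/4},\qquad
Q_{14|23}\gtrsim r^{-3/8}\beta^{15/8}=\alpha^{-3/8}\beta^{3/2}.
$$

It follows that

$$
(Q_{12|34}\,Q_{13|24})^3\,Q_{14|23}\gtrsim\beta^{-3/4}\ge1 .
$$

**Case 3: 2 → 1, 3 → 1, 4 → 1 and 1 → 2.** By symmetry we may assume that r₄ ≤ r₃. Put ρ = max(r₂,r₃) and T = ρ/r₃ ≥ 1. Then r ≤ r₁ρr₃².

By (17) and (16),

$$
I_{13}\gtrsim\rho^{-5/4}M_1+\rho^{-1/4}r_3^2M_3,\qquad I_{24}\gtrsim M_2+M_4 . \tag{18}
$$

Taking geometric means gives I₁₃I₂₄ ≳ ρ^{-3/4}r₃. Hence

$$
Q_{13|24}\gtrsim(r_1\rho r_3^2)^{-3/8}\,r_3^{7/8}\,\rho^{-3/4}\,r_3=r_1^{-3/8}\,T^{-9/8}. \tag{19}
$$

If T = 1 we are done. Otherwise ρ = r₂.

Apply (17) to I₁₂ with the parameter r₃, and apply (16) to I₃₄. Keep one term of each bound in (18). This gives

$$
I_{12}\gtrsim r_3^{-1/4}r_2^2M_2,\qquad I_{34}\gtrsim M_3,\qquad I_{13}\gtrsim r_2^{-5/4}M_1,\qquad I_{24}\gtrsim M_4 .
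$$

Therefore

$$
Q_{12|34}\,Q_{13|24}\gtrsim(r_1r_2r_3^2)^{-3/4}\,(r_1r_2r_3)^{7/8}\,r_3^{-1/4}\,r_2^{3/4}=r_1^{1/8}\,T^{7/8}.
$$

Together with (19), this yields

$$
(Q_{12|34}\,Q_{13|24})^3\,Q_{13|24}\gtrsim T^{3/2}\ge1 . \qquad∎
$$

Lemmas 4 and 5 and Proposition 1 prove Theorem A for smooth graphs with D²φ > 0.

### 4.3. General convex surfaces

Let φ be any convex function on an open convex set Ω. Let Ω′ be an open convex set with compact closure in Ω. Let η_ε be a standard nonnegative mollifier.

For small ε, the function φ_ε = φ∗η_ε + ε|u|² is smooth on Ω′ and satisfies D²φ_ε > 0. As ε → 0, φ_ε → φ uniformly on Ω′.

The distributional Hessian of φ is a measure, and the density of its absolutely continuous part is the Alexandrov Hessian D²φ [EG, Chapter 6]. By Lebesgue's differentiation theorem for measures, D²φ_ε → D²φ almost everywhere. Fatou's lemma and the smooth case give

$$
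\int_{\Omega'}|\hat f(u,\varphi(u))|^2\,(\det D^2\varphi(u))^{1/4}\,du\le C\|f\|_{4/3}^2 .
$$

Letting Ω′ increase to Ω proves the theorem for all convex graphs.

Finally, let S be the boundary of a convex set with nonempty interior. Almost every point of S has a unique outer unit normal. This normal has negative inner product with some e ∈ {±e₁, ±e₂, ±e₃}.

Take e as the vertical direction. The point has no vertical supporting plane, so it projects into the interior of the projection of the convex set. It lies on the lower boundary over that interior, which is the graph of a finite convex function.

Thus six convex graphs cover S up to a null set. This completes the proof of Theorem A. ∎

## 5. Proof of Corollary C

We use Bézout's inequality in the following form. Three polynomial equations in three variables have at most as many nondegenerate solutions as the product of their degrees.

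**Part 1.** Take F(u,z) = φ(u) − z. Each of the first two equations in (2) is linear in z, with coefficient ±1, and the third does not involve z. Eliminating z preserves nondegeneracy. It leaves two equations in u, of degrees at most d and d−1. So m(S) ≤ d(d−1), and Theorem B applies.

**Part 2.** The equations in (2) have degrees at most d, d and d−1. So m(S) ≤ d²(d−1), and Theorem B applies.

**Part 3.** Test (1) on a fixed Schwartz function whose Fourier transform equals 1 on [−2,2]³. This gives

$$
\mathcal R(S)^2\gtrsim\mu\big(S\cap[-2,2]^3\big).
$$

Let d be large, and let T_d(t) = cos(d arccos t) be the Chebyshev polynomial. It satisfies

$$
(1-t^2)\,T_d'^{\,2}=d^2(1-T_d^2),\qquad (1-t^2)\,T_d''=t\,T_d'-d^2T_d .
$$

So |T_d′| ≈ d and −T_d″ ≈ d² at the points of [−½,½] where T_d ∈ [0.6, 0.8].

Each value in [0.6, 0.8] is taken ≳ d times on [−½,½]. The set U = {t ∈ [−½,½] : 0.6 ≤ T_d(t) ≤ 0.7} has measure ≳ 1.

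For the graph of T_d(u₁)+T_d(u₂), the Hessian determinant is ≈ d⁴ on U². The part of the graph over U² therefore has affine measure ≳ d. Hence 𝓡(S) ≳ d^{1/2}.

Now take F = T_d(ξ₁)+T_d(ξ₂)+T_d(ξ₃)−2, where ξ₁, ξ₂, ξ₃ denote the coordinates. Above each point of U² there are ≳ d points of S with |ξ₃| ≤ ½. At these points

$$
\kappa=\nabla F^{\mathsf T}\operatorname{adj}(D^2F)\,\nabla F\approx d^6,
\qquad d\sigma=\frac{d\xi_1\,d\xi_2}{|T_d'(\xi_3)|},\qquad |T_d'(\xi_3)|\approx d .
$$

So μ(S∩[−2,2]³) ≳ d·d^{3/2}·d^{-1} = d^{3/2}. Hence 𝓡(S) ≳ d^{3/4}.

**Part 4.** Cover S by finitely many graphs over open squares, each given by a function that is analytic near the closed square. For one such graph, only bounded c and unit vectors v matter in (2).

The solutions (ξ,c,v) then form a relatively compact semianalytic set. By Gabrielov's theorem, the fibres of such a set under a coordinate projection have a uniformly bounded number of connected components; see [BM, §3].

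A nondegenerate solution is an isolated point of its fibre. So m is finite for each graph, and Theorem B applies. ∎

## References

[AS] F. Abi-Khuzam and B. Shayya, *Fourier restriction to convex surfaces of revolution in ℝ³*, Publ. Mat. 50 (2006), 71–85.

[BM] E. Bierstone and P. Milman, *Semianalytic and subanalytic sets*, Publ. Math. IHÉS 67 (1988), 5–42.

[CKZ1] A. Carbery, C. Kenig and S. Ziesler, *Restriction for flat surfaces of revolution in ℝ³*, Proc. Amer. Math. Soc. 135 (2007), 1905–1914.

[CKZ2] A. Carbery, C. Kenig and S. Ziesler, *Restriction for homogeneous polynomial surfaces in ℝ³*, Trans. Amer. Math. Soc. 365 (2013), 2367–2407.

[CZ] A. Carbery and S. Ziesler, *Restriction and decay for flat hypersurfaces*, Publ. Mat. 46 (2002), 405–434.

[EG] L. C. Evans and R. Gariepy, *Measure Theory and Fine Properties of Functions*, CRC Press, 1992.

[KPV] C. Kenig, G. Ponce and L. Vega, *Oscillatory integrals and regularity of dispersive equations*, Indiana Univ. Math. J. 40 (1991), 33–69.

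[Li] J. Li, *L² affine Fourier restriction theorems for smooth surfaces in ℝ³*, arXiv:2210.15015.

[LSW] L. Li, R. Shen and C. Wang, *An inequality concerning Radon transform and non-radiative linear waves via a geometric method*, arXiv:2201.02284.

[O1] D. Oberlin, *A uniform Fourier restriction theorem for surfaces in ℝ³*, Proc. Amer. Math. Soc. 132 (2004), 1195–1199.

[O2] D. Oberlin, *A uniform Fourier restriction theorem for surfaces in ℝ^d*, arXiv:1010.0531.

[Pa] L. Palle, *Strichartz estimates for mixed homogeneous surfaces in three dimensions*, Anal. PDE 16 (2023).

[Sh] B. Shayya, *An affine restriction estimate in ℝ³*, Proc. Amer. Math. Soc. 135 (2007); *Affine restriction for radial surfaces*, Math. Z. 262 (2009).

[Sj] P. Sjölin, *Fourier multipliers and estimates of the Fourier transform of measures carried by smooth curves in ℝ²*, Studia Math. 51 (1974), 169–182.
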